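\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newcommand{\g}{\mathfrak g}
\newcommand{\R}{\mathbb R}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\begin{center}
{\bf HAAR MEASURES FOR CURRENT GROUPS\\ AND GROUPS OF DIFFEOMORPHISMS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $G$ be the group of smooth maps from a closed manifold to a connected Lie group, or the group of all, of volume-preserving, or of symplectic diffeomorphisms of a closed manifold. On every Sobolev completion of $G$ of sufficiently high order we construct a $\sigma$-finite measure that is exactly invariant under all left translations by $G$. From it we deduce that every continuous unitary representation of $G$ has a dense space of smooth vectors and, in the separable case, is a direct integral of irreducible representations. The measure can be chosen so that the left regular representation is itself irreducible; for current groups this requires a coefficient group with trivial center.
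\end{abstract}

\tableofcontents

\section{Introduction}

Harmonic analysis on a finite-dimensional Lie group begins with the Haar measure. It provides the regular representation, smooth vectors, and the decomposition into irreducible representations. How much of this survives for current groups and groups of diffeomorphisms? By the theorem of Weil and Mackey, a Polish group that is not locally compact has no nonzero $\sigma$-finite left-invariant measure. One must therefore look for a measure on a larger space on which the group acts.

For the abelian group of positive multiplicators with zero integral of the logarithm, the continual Cartan subgroup, such measures exist. They are the measures ${\cal L}^\theta$ studied by Vershik \cite{V1,V2}; see \cite{DS} for recent work on them. They arose from the construction of irreducible representations of current groups with coefficients in groups of rank one \cite{VGG}. Here we ask for an invariant measure for the \emph{whole} noncommutative group, with arbitrary coefficients and over a manifold of arbitrary dimension.

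Let $G$ be one of the groups listed in the abstract, $d$ the dimension of the manifold, and $G^s$ the completion of $G$ in the Sobolev space $H^s$, where $s\ge 5d+12$. We prove three results.

\begin{enumerate}
\item {\it There is a nonzero $\sigma$-finite measure on $G^s$ invariant under left translations by $G$, and even by $G^{s+4d+10}$} (Theorem~\ref{haar}).
\item {\it Every continuous unitary representation of $G$ has a dense space of smooth vectors and is a direct sum of representations that extend to Sobolev completions. If it is separable, it is a direct integral of continuous irreducible representations} (Theorem~\ref{garding}).
\item {\it There is a $G$-invariant measure on $G^s$ whose regular representation is irreducible}, provided that, in the case of currents, the coefficient group has trivial center (Theorem~\ref{irr}). There is no condition on the rank, and groups with Kazhdan's property are allowed.
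\end{enumerate}

Earlier work on these groups deals mainly with \emph{quasi}-invariant measures. On path and loop groups with compact coefficients there are the Wiener and heat kernel measures \cite{AH,MM,Dr}, as well as finitely additive invariant means (see \cite{P}). Shavgulidze \cite{Sha} constructed quasi-invariant measures for the full diffeomorphism group of a manifold. Kosyak \cite{K1} proved the irreducibility of the corresponding regular representations for the interval and the circle; see \cite{K2} for the general program. Oxtoby \cite{Ox} found invariant measures on all Polish groups, but these are not $\sigma$-finite. We know of no earlier construction of exactly invariant $\sigma$-finite measures on the completions of diffeomorphism groups or of semisimple current groups. For volume-preserving and symplectic diffeomorphisms we do not know of an earlier construction even of quasi-invariant ones.

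G\aa rding's theorem on smooth vectors fails for general infinite-dimensional Lie groups \cite{N}. It is known for positive energy representations of loop groups and of the Virasoro group \cite{Z}. Shimomura \cite{Sh1,Sh2} used Shavgulidze's measures to obtain smooth vectors and irreducible decompositions for the full diffeomorphism group, under an additional hypothesis such as continuous extension to diffeomorphisms of finite smoothness. Theorem~\ref{garding} needs no such hypothesis.

Our construction has three ingredients. The first is a linear measure, invariant under sufficiently smooth shifts, of the type introduced by Yamasaki and Kharazishvili (see \cite{Y,GPZ}). The second is a chart in which left translations have the form ``identity plus a smoothing map.'' The idea of seeking such a chart is Shavgulidze's. We obtain one for all our groups at once by integrating the Maurer--Cartan form along the successive smoothings of a group element. The resulting expression is a paraproduct, and its main property is a variant of Bony's paralinearization \cite{B}. The third ingredient is the observation that in this chart the Maurer--Cartan form has a Fredholm determinant. This determinant cancels the Jacobian of a translation, as it does in finite dimension.

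Section~2 treats the linear measure, and Section~3 the chart and the Haar measure. Section~4 concerns arbitrary unitary representations, and Section~5 the regular one.

\section{The groups and the Lebesgue measure on their Lie algebras}

\subsection{The spaces}

Let $X$ be a closed connected Riemannian manifold of dimension $d\ge1$. Throughout, $G$ is one of the following groups:
\begin{itemize}
\item[(a)] $C^\infty(X,L)$, where $L\neq\{1\}$ is a connected Lie group;
\item[(b)] the group of smooth diffeomorphisms of $X$;
\item[(c)] its subgroup preserving a volume form $\Omega$, with $d\geq2$;
\item[(d)] its subgroup preserving a symplectic form $\Omega$.
\end{itemize}
Put $Y=L$ in case (a) and $Y=X$ otherwise, and embed $Y$ in $\R^N$ as a closed submanifold. For an integer $s\ge d+3$, let $G^s$ be the closure of $G$ in the corresponding group of maps of class $H^s$. We use the following standard facts \cite{EM,O}.
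\begin{itemize}
\item $G^s$ is a Polish group and a smooth submanifold of $H^s(X,\R^N)$. Its tangent space at the identity $e$ is the $H^s$-closure $\g^s$ of the Lie algebra $\g$ of $G$.
\item The multiplication $G^{s+l}\times G^s\to G^s$ is of class $C^l$.
\item $G$ is a Fr\'echet--Lie group with the topology of the projective limit of the groups $G^s$, and the inclusions $G\to G^s$ are smooth.
\end{itemize}

The algebra $\g$ consists of sections of a bundle $E$, equal to $X\times\mathfrak l$ or $TX$. In cases (c) and (d) we identify $E$ with a bundle of forms by $\xi\mapsto\iota_\xi\Omega$, so that $\g$ becomes the space of closed forms. Let $\Lambda=(1+\Delta)^{1/2}$, where $\Delta\ge0$ is a Laplacian on $E$, taken to be the Hodge Laplacian in cases (c) and (d). Put $\|u\|_k=\|\Lambda^ku\|_{L^2}$, and use the same notation for $\R^N$-valued functions. The orthogonal projection $\Pi$ onto $\g^0$ commutes with $\Lambda$. By Weyl's law, the number of eigenvalues of $\Lambda$ on $\g$ below $r$ is of exact order $r^d$ as $r\to\infty$. In particular, the inclusions $\g^{k+d+1}\to\g^k$ are of trace class.

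We fix integers
$$s\ge5d+12,\qquad p=s+2d+6,\qquad m=s+3d+7,\qquad s^*=s+4d+10,$$
and a countable dense subgroup $\Gamma\subset G$.

\subsection{The measure $\lambda$}

For $n\ge1$, let $E_n\subset\g$ be the spectral subspace $n!\le\Lambda<(n+1)!$. Denote by $x_n$ the component of $x$ in $E_n$. Put
$$d_n=\max(1,\dim E_n),\qquad \delta_n=n^{-2}d_n^{-1},\qquad \nu_n=n!\sqrt n .$$
On $E_n$ we have $\Lambda=\nu_n^{1+o(1)}$. Also $d_n\le\nu_n^{d+o(1)}$ and $d_n\to\infty$.

Call an index $n$ \emph{special} if it is a factorial, and \emph{ordinary} otherwise. For consecutive special indices $n<n'$ we have $\log\nu_{n'}/\log\nu_n\to\infty$. Consider the continuous quadratic forms $w$ on the fibers of $E$ with $\frac12|v|^2\le w(v)\le2|v|^2$, and fix a countable uniformly dense set $\cal W$ of them. Assign $w_n\in\cal W$ to each special $n$ so that every element of $\cal W$ occurs infinitely often. Define a Euclidean norm on $E_n$ by
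$$|y|_n=\begin{cases}\nu_n^{s+1}\|y\|_0,& n\text{ ordinary},\\[1mm]
\nu_n^{p}\,d_n^{-1/2}\big(\int_Xw_n(y)\big)^{1/2},& n\text{ special},\end{cases}$$
and let $B_n$ be its closed unit ball. The special indices matter only in Section~5. Until then we use just two immediate consequences of the definition:
\begin{equation}\label{box}
\sum_n\sup_{y\in B_n}\|y\|_s<\infty,\qquad\quad
|y_n|_n\le Cn^{-2}\delta_n\|y\|_m\quad(y\in\g^m).
\end{equation}

Let $\lambda_n$ be the Lebesgue measure on $E_n$ with $\lambda_n(B_n)=1$. The measure $\prod_{n\le k}\lambda_n\times\prod_{n>k}\lambda_n|_{B_n}$ is concentrated on
$$Q_k=\{x:\ x_n\in B_n\text{ for all }n>k\}\subset\g^s,$$
and it is the restriction to $Q_k$ of the next measure of this sequence.

\begin{definition}
The measure $\lambda$ on $\g^s$ is the increasing limit of these measures.
\end{definition}

Bounded closed subsets of $Q_k$ are compact and have finite measure, so $\lambda$ is $\sigma$-finite. Nonempty open sets have positive measure. Since $\sum d_n\delta_n<\infty$, we also have the following two properties.
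\begin{itemize}
\item[(L1)] For almost every $x$, $|x_n|_n\le1-\delta_n$ for all large $n$.
\item[(L2)] For all $C$ and $k$, the set of $x$ with $\|x\|_s\le C$ and $|x_n|_n\le1+C\delta_n$ for $n>k$ has finite measure.
\end{itemize}

\subsection{Nonlinear changes of variables}

The next lemma is an analog of Ramer's formula for Gaussian measures \cite{R}.

\begin{lemma}\label{change}
Let $\Phi=\mathrm{id}+R$ be a $C^1$ diffeomorphism between open subsets of $\g^s$, where $R$ is $C^1$ as a map into $\g^m$. Then, for Borel sets $A$ in its domain,
$$\lambda(\Phi A)=\int_A|\det D\Phi|\,d\lambda,$$
where $\det$ is the Fredholm determinant.
\end{lemma}

\begin{proof}
Let $P_j$ be the projection onto $E_1\oplus\dots\oplus E_j$, and let $\Phi_j=\mathrm{id}+P_jR$. Take a small ball $O$ on which $R$ and $DR$ are bounded with values in $\g^m$. The operators $1-P_j:\g^m\to\g^s$ tend to zero in trace norm. Hence $\Phi_j$, $D\Phi_j$ and $\det D\Phi_j$ converge uniformly on $O$ to $\Phi$, $D\Phi$ and $\det D\Phi$. If $O$ is small and $j$ is large, then $D\Phi_j$ is close on $O$ to a fixed invertible operator, so $\Phi_j$ is injective on $O$. As $\Phi_j$ changes only finitely many coordinates, Fubini's theorem and the finite-dimensional formula give
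$$(\Phi_j)_*\big(|\det D\Phi_j|\,\lambda|_O\big)\le\lambda .$$

Put $O_k=\{x\in O:|x_n|_n\le1-\delta_n\text{ for }n>k\}$. By \eqref{box}, for large $k$ all the sets $\Phi_j(O_k)$ lie in one compact set $Q\subset Q_k$. For bounded continuous $\phi\ge0$ we thus have
$$\int_{O_k}\phi(\Phi_jx)\,|\det D\Phi_j(x)|\,d\lambda(x)\le\int_Q\phi\,d\lambda .$$
Both $O_k$ and $Q$ have finite measure. Letting $j\to\infty$, we obtain $\Phi_*(|\det D\Phi|\,\lambda|_{O_k})\le\lambda$. By (L1), the same holds with $O$ in place of $O_k$. Countably many such balls cover the domain, and $\Phi$ is injective, so
$$\Phi_*(|\det D\Phi|\,\lambda)\le\lambda .$$
The map $\Phi^{-1}=\mathrm{id}-R\circ\Phi^{-1}$ satisfies the same hypotheses, and this gives the opposite inequality on the image of $\Phi$.
\end{proof}

\section{Construction of the Haar measure}

\subsection{Approximating sequences}

Let $S_j$, $j\ge0$, be the spectral projection $\Lambda<2^j$, so that $S_0=0$, and let $\Delta_j=S_{j+1}-S_j$. Fix an integer $M\ge0$. We say that a sequence of functions, or of sections of a vector bundle, has \emph{order} $\rho$ if
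$$\|z_j\|_{C^k}\le C2^{j(k+\rho)},\qquad 0\le k\le M,\quad j\ge0 .$$
Orders add under multiplication. A series of order $\rho$ converges in $C^M$ if $M+\rho<0$. Since $H^{k+d}\subset C^k$, for $u\in H^t$ the sequence $\Delta_ju$ has order $d-t$. If $t\le0$, so does $S_ju$.

Put $\sigma=s-d-\frac32$. We say that a sequence $u_j\in C^M$ \emph{approximates} $u$ if $u_j\to u$ uniformly and $u_{j+1}-u_j$ has order $-\sigma$. For example, $S_ju$ approximates $u$ whenever $u\in H^{s-1}$.

\begin{lemma}\label{approx}
{\rm1.} An approximating sequence has order $0$. Two sequences that approximate the same function differ by a sequence of order $-\sigma$.

{\rm2.} If $u_j$ and $v_j$ approximate $u$ and $v$, then $u_jv_j$ approximates $uv$. If $u$ takes values in $\R^N$ and $F$ is of class $C^{M+1}$ on $X\times\R^N$, then $F(x,u_j(x))$ approximates $F(x,u(x))$.

The resulting constants are bounded when the data are bounded.
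\end{lemma}

\begin{proof}
1. The first claim follows by summing the increments. Let $z_j$ be the difference of two approximations of one function. For $k<\sigma$ estimate $\|z_j\|_{C^k}$ by summing the increments with indices $i\ge j$. For $k>\sigma$ use $z_0$ and the increments with $i<j$. Since $\sigma$ is not an integer, this covers all $k$, and both sums are $O(2^{j(k-\sigma)})$.

2. An increment of $u_jv_j$ is a sum of two products of a sequence of order $0$ and a sequence of order $-\sigma$. An increment of $F(x,u_j)$ is $u_{j+1}-u_j$ multiplied by $\int_0^1F'_y(x,(1-\tau)u_j+\tau u_{j+1})\,d\tau$. By the chain rule, this integral has order $0$.
\end{proof}

Define the paraproduct
$$T_au=\sum_{j\ge0}(S_ja)(\Delta_ju).$$
It is a bounded bilinear map $H^{s-1}\times H^s\to H^s$. Indeed, $S_ja$ has order $0$, so the $j$th term $z_j$ satisfies $\|z_j\|_k\le C\|a\|_{s-1}2^{jk}\|\Delta_ju\|_0$ for $k=s\pm1$. Hence
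$$\|\Delta_iz_j\|_s\le C2^{-|i-j|}\|a\|_{s-1}\|\Delta_ju\|_s,$$
and Young's inequality in $\ell^2$ applies. Summation by parts gives
\begin{equation}\label{parts}
T_au=au-\sum_{j\ge0}(\Delta_ja)(S_{j+1}u).
\end{equation}

\subsection{A chart adapted to left translations}

For $g\in G^s$ and $x\in X$, define a linear map $a[g](x):\R^N\to E_x$ as follows. First project orthogonally onto $T_{g(x)}Y$. Then apply the left translation by $g(x)^{-1}$ in case (a), and $(Dg_x)^{-1}$ in the other cases. Thus $u\mapsto a[g]u$ is the left Maurer--Cartan form. It maps $T_gG^s$ into $\g^{s-1}$: this is clear for $g\in G$ and follows in general by continuity. Since $a[g](x)$ is a smooth function of the $1$-jet of $g$ at $x$, the map $g\mapsto a[g]$ is smooth from $G^s$ to $H^{s-1}$.

A left translation has the form $(fg)(x)=F(x,g(x))$, where $F(x,y)$ is $f(x)y$ or $f(y)$. Extend $F$ to $X\times\R^N$ using the nearest point retraction onto $Y$ and a fixed cutoff function equal to $1$ near $Y$. The left invariance of the Maurer--Cartan form then becomes the identity
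\begin{equation}\label{mc}
a[fg]\;F'_y(\cdot,g)=a[g].
\end{equation}

\begin{lemma}\label{chart}
There is a smooth map $\Psi:G^s\to\g^s$ with $\Psi(e)=0$ and the following properties.

{\rm1.} For $u\in T_gG^s$,
$$D\Psi_g(u)=(1+K_g)(a[g]u),$$
where $K_g:\g^0\to\g^{d+1}$ is a bounded operator depending smoothly on $g\in G^s$, and $K_e=0$. If $g\in G$, then $K_g$ is bounded from $\g^0$ to every $\g^k$.

{\rm2.} For every integer $k$ with $s\le k\le m$, the map
$$R(f,g)=\Psi(fg)-\Psi(g)$$
is of class $C^1$ from $G^{k+d+3}\times G^s$ to $\g^k$. For every $r$ there is $t$ such that $R$ is of class $C^r$ from $G^t\times G^s$ to $\g^m$.
\end{lemma}

\begin{proof}
Regard $g$ as an $\R^N$-valued function and put
$$\Psi_0(g)=\Pi\,T_{a[g]}\,g .$$
This is a smooth map $G^s\to\g^s$.

1. Write $a=a[g]$, and let $\dot a$ be the derivative of $a[g]$ in the direction $u$. By \eqref{parts},
$$D\Psi_0(u)=au+\Pi\sum_j\big((S_j\dot a)(\Delta_jg)-(\Delta_ja)(S_{j+1}u)\big).$$
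The vector $u$ is obtained from $\zeta=au$ by multiplication by a matrix, and $\dot a$ is obtained from $u$ by a first-order differential operator. All coefficients lie in $H^{s-1}$ and depend smoothly on $g$. So for any $\zeta\in\g^0$ the same formulas define $u\in H^0$ and $\dot a\in H^{-1}$.

The terms of the series then have order $d+1-\sigma$. Since $\sigma>2d+2$, the series converges in $C^{d+1}$. Denote its projection by $K_g^0\zeta$. The operator $K^0_g:\g^0\to\g^{d+1}$ is a sum of bounded multilinear expressions in $g$, $a$ and the coefficients, so it depends smoothly on $g$. If $g$ is smooth, then $\Delta_jg$ and $\Delta_ja$ have every negative order, and $K_g^0$ maps into every $\g^k$. Therefore
$$\Psi(g)=\Psi_0(g)-\Psi_0(e)-K_e^0\,\Pi\,a[e](g-e)$$
satisfies claim 1. The added terms are smooth maps from $G^s$ to every $\g^k$.

2. We first show that $R$ is locally bounded on $G^{k+d+3}\times G^s$ with values in $\g^{k+1}$. Take $M=k+1$. Then $F\in C^{M+2}$, and $M\le m+1<2\sigma$ because $s\ge5d+12$. Put $h=fg$ and $b=a[h]$, and denote by $g_j,h_j,a_j,b_j$ the images of $g,h,a,b$ under $S_j$. Let
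$$z_j=h_j-F(\cdot,g_j),\qquad c_j=\int_0^1F'_y(\cdot,g_j+\tau\Delta_jg)\,d\tau .$$
Both $h_j$ and $F(\cdot,g_j)$ approximate $h$. By \eqref{mc}, both $b_jc_j$ and $a_j$ approximate $a$. By Lemma~\ref{approx}, the sequences $z_j$ and $b_jc_j-a_j$ have order $-\sigma$.

We have $\Delta_jh=c_j\Delta_jg+z_{j+1}-z_j$ and $b_0=0$. Summation by parts gives
$$T_bh-T_ag=\sum_j(b_jc_j-a_j)\,\Delta_jg-\sum_j(\Delta_jb)\,z_{j+1}.$$
Each term is a product of \emph{two} factors of order $-\sigma$. Hence both series converge in $C^M$, with locally uniform bounds. This proves the local boundedness.

Now let $t\ge k+d+3$ and $l=t-s$. The map $R:G^t\times G^s\to\g^s$ is of class $C^l$. On a small coordinate ball we therefore have
$$\|\Delta_jR\|_k\le C2^{-j},\qquad \|D^l\Delta_jR\|_k\le C2^{j(k-s)}.$$
The Landau--Kolmogorov inequality, applied on line segments, gives on a smaller ball
$$\|D^r\Delta_jR\|_k\le C2^{-j(1-r(k-s+1)/l)},\qquad r\le l .$$
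So $R=\sum_j\Delta_jR$ is of class $C^r$ into $\g^k$ as soon as $l>r(k-s+1)$. For $r=1$ this holds with $t=k+d+3$.
\end{proof}

\subsection{The invariance theorem}

\begin{theorem}[Haar measure]\label{haar}
There is a $\sigma$-finite Borel measure $\mu$ on $G^s$, positive on nonempty open sets, such that
$$\mu(fA)=\mu(A)$$
for all Borel sets $A\subset G^s$ and all $f\in G^{s^*}$, in particular for all $f\in G$. The action of $G^{s^*}$ by left translations on $L^1(\mu)$ and on $L^2(\mu)$ is strongly continuous.
\end{theorem}

\begin{proof}
The operator $K_g$ is of trace class on $\g^0$ and is continuous in $g$ in the trace norm. Thus
$$J(g)=\det(1+K_g)$$
is a continuous function on $G^s$, and $J(e)=1$. By the inverse function theorem, there is a neighborhood $U$ of $e$ on which $\frac12<J<2$ and which $\Psi$ maps diffeomorphically onto an open ball centered at $0$. Put
$$\mu_U(A)=\int_{\Psi(A)}\frac{d\lambda(x)}{J(\Psi^{-1}x)},\qquad A\subset U .$$

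Let $f\in G^{s^*}$. In the chart $\Psi$, the translation by $f$ is the map
$$\Phi_f(x)=x+R(f,\Psi^{-1}x),$$
defined on $\Psi(U\cap f^{-1}U)$. Since $s^*=m+d+3$, it satisfies the hypotheses of Lemma~\ref{change}. We claim that
\begin{equation}\label{cocycle}
J(fg)=\det D\Phi_f(\Psi g)\cdot J(g),\qquad g,\,fg\in U.
\end{equation}

If $f,g\in G$, the chain rule gives $1+K_{fg}=D\Phi_f(\Psi g)(1+K_g)$ on $\g^s$. In this case $K_g$ and $K_{fg}$ are of trace class on $\g^s$ too. The determinants computed on $\g^s$ and on $\g^0$ coincide, since both are limits of the same principal minors in an eigenbasis of $\Lambda$. This proves \eqref{cocycle} for smooth $f$ and $g$. Such pairs are dense, and both sides are continuous in $(f,g)\in G^{s^*}\times G^s$. So \eqref{cocycle} holds in general.

Lemma~\ref{change} and \eqref{cocycle} show that $\mu_U(fA)=\mu_U(A)$ whenever $A$ and $fA$ lie in $U$. The sets $\gamma U$, $\gamma\in\Gamma$, cover $G^s$, and the translates of $\mu_U$ agree on their intersections. They define a $\sigma$-finite measure $\mu$, positive on nonempty open sets. It is invariant under $f\in G^{s^*}$, because the local invariance applies to all the elements $\gamma'^{-1}f\gamma$.

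Finally, the spaces $L^1(\mu)$ and $L^2(\mu)$ are separable, and the matrix elements of the action are Borel functions by Fubini's theorem. So the action is a Borel homomorphism of the Polish group $G^{s^*}$ into the group of isometries with the strong topology. Such a homomorphism is continuous \cite[Theorem~9.10]{Ke}.
\end{proof}

\begin{corollary}\label{cor}
{\rm1.} There is a probability measure on $G^s$ that is invariant under inversion and quasi-invariant under both left and right translations by $G$.

{\rm2.} Every orbit of a Borel action of $G^s$ carries a $G$-quasi-invariant probability measure.
\end{corollary}

\begin{proof}
Let $g$ and $h$ be independent random elements of $G^s$ whose common law is equivalent to $\mu$. For the first claim take the law of $gh^{-1}$. For the second take the law of $gz$, where $z$ is a point of the orbit.
\end{proof}

The second claim applies, for example, to gauge orbits of connections of class $H^{s-1}$, and to spaces of knots under volume-preserving diffeomorphisms.

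\section{Smooth vectors and decomposition of representations}

A vector in a representation of $G$ is called \emph{smooth} if its orbit map is of class $C^\infty$ on $G$.

\subsection{Smooth densities}

\begin{lemma}\label{bump}
Every neighborhood of $e$ in $G^s$ contains the support of a function $\phi\ge0$ with $\int\phi\,d\mu=1$ that is a smooth vector of $L^1(\mu)$.
\end{lemma}

\begin{proof}
Choose a smooth function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. Put
$$\phi_0(x)=\chi_0(x_1,\dots,x_k)\prod_{n>k}\chi\Big(\frac{|x_n|_n-1}{\delta_n}\Big),$$
where $k$ is large and $\chi_0\ge0$ is a smooth bump function with small support near $0$. The support of $\phi_0$ is compact and as small as we wish. Its integral is finite, and it is positive because $\prod_{n>k}(1-\delta_n)^{d_n}>0$.

By \eqref{box}, the derivative of order $j\ge1$ of the $n$th factor along $\g^m$ has norm at most $C_jn^{-2j}$. So the partial products, which converge pointwise, have uniformly bounded derivatives of each order along $\g^m$. It follows that $y\mapsto\phi_0(x+y)$ is smooth on $\g^m$, and each of its derivatives is bounded uniformly in $x$ and $y$.

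Let $\phi=\phi_0\circ\Psi$ on $U$ and $\phi=0$ elsewhere. Fix $r$, and choose $t$ so that $R:G^t\times G^s\to\g^m$ is of class $C^{r+1}$. By compactness, there are a neighborhood $W$ of $\operatorname{supp}\phi$ and a coordinate ball $O$ around $e$ in $G^t$ with the following properties: $OW\subset U$, $O^{-1}\operatorname{supp}\phi\subset W$, and the derivatives of $R$ of order at most $r+1$ are bounded on $O\times W$. For $f\in O$ we have $\phi(fg)=0$ if $g\notin W$, and
$$\phi(fg)=\phi_0\big(\Psi(g)+R(f,g)\big)\quad\text{if }g\in W .$$
The derivatives in $f$ of order at most $r+1$ are thus bounded uniformly in $g$. By \eqref{box} and (L2), all the functions $\phi(f\,\cdot)$, $f\in O$, vanish outside one set of finite measure. Taylor's formula now shows that $f\mapsto\phi(f\,\cdot)$ is of class $C^r$ from $O$ to $L^1(\mu)$.

Hence the orbit map of $\phi$ is of class $C^r$ near $e$ in $G$, and by translation on all of $G$. Since $r$ is arbitrary, it remains only to normalize $\phi$.
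\end{proof}

\subsection{Averaging over the completion}

A representation of $G$ is not defined on $G^s$, where the measure lives. The first step of the next proof removes this difficulty.

\begin{theorem}\label{garding}
Let $\pi$ be a strongly continuous unitary representation of $G$ in a Hilbert space $\cal H$.

{\rm1.} The smooth vectors are dense in $\cal H$.

{\rm2.} The representation $\pi$ is a direct sum of representations each of which extends continuously to some group $G^t$.

{\rm3.} If $\cal H$ is separable, then $\pi$ is a direct integral of strongly continuous irreducible unitary representations of $G$.
\end{theorem}

\begin{proof}
1. Let $v\in\cal H$ and $\varepsilon>0$. There are $s\ge5d+12$ and an open neighborhood $W_0$ of $e$ in $G^s$ such that $\|\pi(f)v-v\|\le\varepsilon$ for $f\in W_0\cap G$. For $g\in G^s$ put
$$C(g)=\bigcap_{W\ni g}\overline{\operatorname{conv}}\,\{\pi(f)v:\ f\in W\cap G\},$$
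where $W$ runs over the open neighborhoods of $g$ in $G^s$. This closed convex set is nonempty by weak compactness. Let $\beta(g)$ be its element of least norm. Since $C(fg)=\pi(f)C(g)$ for $f\in G$, we have
$$\beta(fg)=\pi(f)\beta(g),\qquad \|\beta(g)\|\le\|v\|,\qquad \|\beta(g)-v\|\le\varepsilon\ \text{ on }W_0 .$$

The map $\beta$ is Borel and has separable range. To see this, enumerate $\Gamma=\{\gamma_i\}$ and fix a metric on $G^s$. Let $\beta_{n,k}(g)$ be the element of least norm in the convex hull of the vectors $\pi(\gamma_i)v$ with $i\le k$ and $\operatorname{dist}(\gamma_i,g)<1/n$, or $0$ if there are none. This is a simple Borel function. Elements of least norm converge along monotone sequences of bounded closed convex sets, so $\beta=\lim_n\lim_k\beta_{n,k}$.

By Theorem~\ref{haar}, the bounded operator
$$I:L^1(\mu)\to{\cal H},\qquad I\phi=\int\phi(g)\beta(g)\,d\mu(g),$$
commutes with the action of $G$. Take $\phi$ from Lemma~\ref{bump} with support in $W_0$. Then $I\phi$ is a smooth vector, and $\|I\phi-v\|\le\varepsilon$.

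2. Let ${\cal H}_t$ be the set of vectors whose orbit map is continuous in the topology induced on $G$ by $G^t$. These are increasing closed invariant subspaces, and on ${\cal H}_t$ the representation extends by continuity to $G^t$. The vector $I\phi$ above lies in ${\cal H}_{s^*}$. So the union of the subspaces ${\cal H}_t$ is dense, and we take their successive orthogonal differences.

3. By claim 2 we may assume that $\pi$ extends to $G^s$, with $s\ge5d+12$. Choose a maximal abelian subalgebra of $\pi(\Gamma)'=\pi(G^s)'$. By Mautner's theorem \cite[\S8.5]{Di}, it gives a decomposition $\pi|_\Gamma=\int^\oplus\pi_\omega$ into irreducible representations of $\Gamma$ in spaces ${\cal H}_\omega$. All the operators $\pi(g)$, $g\in G^s$, are decomposable.

For $v\in\cal H$ choose a jointly measurable version $\beta(g,\omega)$ of $(\pi(g)v)(\omega)$. By Fubini's theorem, for almost every $\omega$ the relations
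$$\|\beta(g,\omega)\|=\|v(\omega)\|,\qquad\beta(\gamma g,\omega)=\pi_\omega(\gamma)\beta(g,\omega)\quad(\gamma\in\Gamma)$$
hold for almost every $g$. So $\phi\mapsto\int\phi(g)\beta(g,\omega)\,d\mu(g)$ is a bounded operator $L^1(\mu)\to{\cal H}_\omega$ commuting with $\Gamma$. The vectors in its range have orbit maps that are continuous in the topology induced on $\Gamma$ by $G$.

These vectors are the components of $\int\phi(g)\pi(g)v\,d\mu(g)$. Countably many integrals of this form are dense in $\cal H$, so their components are total in almost every ${\cal H}_\omega$. Thus almost every $\pi_\omega$ is strongly continuous and extends to $G$. The equality $\pi(f)=\int^\oplus\pi_\omega(f)$ passes from $\Gamma$ to $G$ by dominated convergence.
\end{proof}

\section{Irreducibility of the regular representation}

In this section $\pi$ is the left regular representation of $G$ in $L^2(\mu)$, that is, $(\pi(f)\phi)(g)=\phi(f^{-1}g)$. As in Kosyak's work \cite{K1,K2}, the plan is to recover the multiplication operators from the operators of the representation. We obtain them as weak limits of translations by small, rapidly oscillating elements.

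\subsection{Weak limits of translations}

By a \emph{wave} with amplitude $V$ we mean a family
$$\xi_\nu=V\cos\nu\theta+\nu^{-1}V'\sin\nu\theta\ \in\g,\qquad\nu\ge1,$$
where $V$ and $V'$ are smooth sections of $E$, and $\theta$ is a smooth function with no critical points on their supports. In cases (a) and (b), every section with small support is an amplitude. In cases (c) and (d), waves are given by $\iota_{\xi_\nu}\Omega=\nu^{-1}d(\alpha\sin\nu\theta)$, where $\alpha$ is a $(d-2)$-form or a function, respectively. So in every case there is an amplitude that is nonzero at a given point and is supported in a given neighborhood of it. The adjoint action of $G$ takes waves to waves.

For $g\in G^s$ we write $\Ad_g^{-1}V$ for the section $x\mapsto\Ad_{g(x)}^{-1}V(x)$ in case (a), and $x\mapsto(Dg_x)^{-1}V(g(x))$ otherwise. For $w\in\cal W$ put
$$\kappa_{w,V}(g)=\Big(\frac12\int_Xw(\Ad_g^{-1}V)\Big)^{1/2}.$$
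Let $c(\kappa)=\mathbb P(|Z|\ge\kappa/2)$, where $Z$ is a standard Gaussian variable.

\begin{lemma}\label{limit}
Let $\xi_\nu$ be a wave with amplitude $V$, and let $f_n=\exp(\nu_n^{-p}\xi_{\nu_n})$. As $n\to\infty$ along the special indices with $w_n=w$, the operators $\pi(f_n^{-1})$ converge weakly to the operator of multiplication by $c\circ\kappa_{w,V}$.
\end{lemma}

\begin{proof}
We write $\nu=\nu_n$ and $\xi=\xi_{\nu_n}$, so that $\|\xi\|_{C^k}=O(\nu^k)$. The elements $\exp(\tau\nu^{-p}\xi)$, $|\tau|\le1$, tend to $e$ in $G^s$ uniformly in $\tau$.

{\it Step 1: reduction to the chart.} The sets $\gamma U$ cover $G^s$. Conjugation by $\gamma$ takes waves to waves, and $\kappa_{w,V}(\gamma g)=\kappa_{w,\Ad_\gamma^{-1}V}(g)$. So it suffices to consider functions with compact support in $U$. Their translates are supported in $U$ for large $n$.

Put $g=\Psi^{-1}x$ and $y(x)=R(f_n,g)$. By density, and since the factor $1/J$ can be absorbed into $\psi$, it is enough to prove that
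\begin{equation}\label{goal}
\int_{Q_k}(\phi1_{Q_k})(x+y(x))\,\psi(x)\,d\lambda\ \longrightarrow\ \int_{Q_k}\phi(x)\psi(x)\,c(\kappa_{w,V}(g))\,d\lambda
\end{equation}
for every $k$ and all bounded continuous $\phi,\psi$ vanishing outside a closed ball centered at $0$ inside $\Psi(U)$. Here $x$ ranges over a compact set of finite measure, and the $O(\cdot)$ estimates below are uniform on this set.

{\it Step 2: the size of the shift.} By Lemma~\ref{chart},
$$y(x)=\nu^{-p}\int_0^1A_\xi\big(\exp(\tau\nu^{-p}\xi)g\big)\,d\tau,\qquad\text{where }A_\xi(g)=(1+K_g)\Ad_g^{-1}\xi .$$
The vector $A_\xi(g)$ is the derivative of $R(f,g)$ at $f=e$ in the direction $\xi$. Hence, locally uniformly in $g$ and $g'$,
$$\|A_\xi(g)\|_j\le C\nu^{j+d+3}\quad(s\le j\le m),$$
$$\|A_\xi(g)\|_0\le C,\qquad\|A_\xi(g)-A_\xi(g')\|_0\le C\nu\|g-g'\|_s .$$
The first bound comes from claim 2 of Lemma~\ref{chart}, and the other two from claim 1. Consequently,
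\begin{equation}\label{shift}
\begin{gathered}
\|y\|_0=O(\nu^{-p}),\qquad\|y\|_s=O(\nu^{-d-3}),\\
\|y\|_{s+d+2}=O(\nu^{-1}),\qquad\|y\|_m=O(\nu^{2d+4}).
\end{gathered}
\end{equation}
The same bounds hold for the integrals over $[0,\tau]$.

{\it Step 3: the blocks $i\ne n$.} From \eqref{shift} and the definition of the norms,
$$d_i|y_i|_i\le C\cdot\begin{cases}
\nu_i^{-1/2}\,\nu^{-1},& i\text{ ordinary},\\
\nu_i^{p+d+1}\,\nu^{-p},& i<n\text{ special},\\
\nu_i^{-1/2}\,\nu^{2d+4},& i>n\text{ special}.
\end{cases}$$
The three lines use the norms of order $s+d+2$, $0$ and $m$, respectively. By the sparseness of the special indices, $\sum_{i\ne n}d_i\sup_x|y_i(x)|_i\to0$. The shell $1-\eta\le|x_i|_i\le1$ has measure at most $d_i\eta$. So, outside a set of measure $o(1)$, we have $x_i+y_i\in B_i$ for all $i>k$ with $i\ne n$.

{\it Step 4: the block $n$.} Let $\hat x=x-x_n$ and $\hat g=\Psi^{-1}\hat x$. For $x_n\in B_n$ we have $\|x_n\|_s\le\nu^{s-p+d/2+o(1)}=O(\nu^{-d-3})$. Together with \eqref{shift} and the Lipschitz bound for $A_\xi$, this gives
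$$\nu^py(x)=A_\xi(\hat g)+O(\nu^{-d-2})=A_\xi(g)+O(\nu^{-d-2})\quad\text{in }\g^0 .$$
Let $z$ be the component of $\nu^{-p}A_\xi(\hat g)$ in $E_n$. It does not depend on $x_n$, and $|y_n-z|_n=o(1/d_n)$. So, outside a set of measure $o(1)$, the conditions $x_n+y_n\in B_n$ and $x_n+z\in B_n$ are equivalent. We may also replace $\phi(x+y)\psi(x)$ by $\phi(\hat x)\psi(\hat x)$. Integrating first in $x_n$, we see that the left side of \eqref{goal} equals
\begin{equation}\label{overlap}
\int_{Q_k}\phi(\hat x)\psi(\hat x)\,\lambda_n\big(B_n\cap(B_n-z)\big)\,d\lambda+o(1).
\end{equation}

Fix $x$. The section $\zeta=\Ad_g^{-1}\xi$ has the form of a wave with amplitude $\Ad_g^{-1}V$, with coefficients and phase of class $C^2$ at least. Thus $\|\zeta\|_1=O(\nu)$, and one integration by parts gives $\|\zeta\|_{-1}=O(\nu^{-1})$. Since $\nu=n!\sqrt n$, the part of $\zeta$ outside $E_n$ tends to zero in $L^2$. Also $\zeta\to0$ weakly, so $K_g\zeta\to0$ in norm. Finally, $\int_Xw(\zeta)\to\kappa_{w,V}(g)^2$ by the Riemann--Lebesgue lemma. By the definition of $|\cdot|_n$,
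$$\sqrt{d_n}\,|z|_n\to\kappa_{w,V}(g).$$

The intersection of two unit balls whose centers are at distance $|z|_n$ is the union of two equal caps. Its normalized volume is therefore $\mathbb P(|\eta|\ge|z|_n/2)$, where $\eta$ is one coordinate of a uniform point of $B_n$. By the Maxwell--Poincar\'e lemma, the law of $\sqrt{d_n}\,\eta$ tends to the standard Gaussian law. So this volume tends to $c(\kappa_{w,V}(g))$. Dominated convergence in \eqref{overlap} proves \eqref{goal}.
\end{proof}

\subsection{Ergodic components}

\begin{theorem}[Irreducibility]\label{irr}
In case {\rm(a)} assume that $L$ has trivial center. Then, in all four cases, there is a nonzero $\sigma$-finite Borel measure on $G^s$, invariant under left translations by $G^{s+8d+20}$, for which the left regular representation of $G$ is strongly continuous, faithful and irreducible.
\end{theorem}

\begin{proof}
We first check that the functions $\kappa_{w,V}$ separate the points of $G^s$. Suppose that they all agree at $g$ and $g'$. The linear span of $\cal W$ is dense in the space of all continuous fiberwise quadratic forms. Hence $\Ad_g^{-1}V=\pm\Ad_{g'}^{-1}V$ at each point, for every amplitude $V$.

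For diffeomorphisms this forces $g(x)=g'(x)$, since otherwise some amplitude vanishes at exactly one of these two points. For currents, $V(x)$ is arbitrary, so the adjoint operator of $g'(x)g(x)^{-1}$ is $\pm1$. The algebra $\mathfrak l$ is not abelian, so $-1$ is not an automorphism of it. As the center of $L$ is trivial, $g(x)=g'(x)$.

The functions $\kappa_{w,V}$ are continuous, so countably many of them already separate points and generate the Borel $\sigma$-field. The function $c$ is strictly decreasing on $[0,\infty)$. By Lemma~\ref{limit}, $\pi(G)''$ contains $L^\infty(\mu)$, which is maximal abelian. Therefore the commutant $\pi(G)'$ consists of multiplications by invariant functions. By continuity it coincides with $\pi(\Gamma)'$ and with $\pi(G^{s^*})'$.

Choose a Borel function $h>0$ with $\int h\,d\mu=1$. Disintegrate $h\mu$ over the $\sigma$-field of sets that are invariant mod $0$, and divide the conditional measures by $h$. This gives $\mu=\int\mu_\omega\,dP(\omega)$ with nonzero $\sigma$-finite measures $\mu_\omega$. By the uniqueness of disintegration, for each $f\in G^{s^*}$ we have $f_*\mu_\omega=\mu_\omega$ for almost every $\omega$. In particular, almost every $\mu_\omega$ is $\Gamma$-invariant. The diagonal algebra of the decomposition $L^2(\mu)=\int^\oplus L^2(\mu_\omega)\,dP$ is the whole commutant $\pi(\Gamma)'$. So almost every $L^2(\mu_\omega)$ is irreducible under $\Gamma$ \cite[\S8.5]{Di}.

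It remains to find one $\omega$ that works for uncountably many translations at once. Apply Theorem~\ref{haar} with $s^*$ in place of $s$. It gives a measure $\mu'$ on $G^{s^*}$ invariant under $G^{s+8d+20}$. The relation $f_*\mu_\omega=\mu_\omega$ is measurable in $(f,\omega)$, because it can be tested on countably many functions of the form $h\phi$ with $\phi\ge0$ bounded and continuous. By Fubini's theorem, for almost every $\omega$ the stabilizer $H_\omega\subset G^{s^*}$ of $\mu_\omega$ has full $\mu'$-measure. For any $f\in G^{s+8d+20}$ the coset $fH_\omega$ then has full measure too. So it meets $H_\omega$, and hence $f\in H_\omega$.

Thus almost every $\mu_\omega$ is invariant under $G^{s+8d+20}$ and gives an irreducible representation of $G$. Strong continuity follows as in Theorem~\ref{haar}. The representation is faithful because the action is free.
\end{proof}

\medskip\noindent
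{\bf Remark.} The measure of Theorem~\ref{irr} is ergodic, and its right translate by any $g\ne e$ is singular to it. Indeed, two ergodic $\Gamma$-invariant measures are either singular or proportional. In the second case the right translation would be a nonscalar operator commuting with the representation. This agrees with Ismagilov's conjecture on regular representations (see \cite{K2}).

\bigskip\noindent
{\bf Concluding remarks.}

\smallskip
{\bf1.} Our measures lack several properties of the measures ${\cal L}^\theta$. They depend on the choice of the balls $B_n$, so there is no uniqueness theorem. They also use the smooth structure of $X$. We do not claim invariance under measure-preserving rearrangements of $X$, or a factorization of $L^2(\mu)$ into a continuous tensor product. The numbers $5d+12$ and $4d+10$ have not been optimized, but by the Weil--Mackey theorem some loss of smoothness is unavoidable.

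\smallskip
{\bf2.} Suppose that an extension of $G$ acts by measurable unitary maps on a Hermitian line bundle over an orbit of $G^s$, covering the action of $G$. By Corollary~\ref{cor}, it has a unitary representation in the space of square-integrable sections. Line bundles over spaces of connections are the setting of the Mickelsson--Faddeev extensions \cite{Mi}. We have not studied whether the representations obtained in this way satisfy any positivity condition on the energy.

\end{document}
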